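\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Act}{\mathcal{A}}
\newcommand{\Gen}{\mathcal{G}}
\newcommand{\Tower}{\mathcal{T}^+}
\newcommand{\spinc}{\mathfrak{s}}
\newcommand{\SpinC}{\mathrm{Spin}^c}
\newcommand{\HFred}{HF_{\mathrm{red}}}
\newcommand{\tb}{\mathrm{tb}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\Alt}{\mathrm{Alt}}

\title{Reeb chords and ECH capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the ECH capacities of a star-shaped domain in $\R^4$ can be prescribed at will, provided that they increase quickly enough. For each $n$ there is a constant $C$ such that any positive numbers $a_1,\dots,a_n$ with $a_k\geq Ca_{k-1}$ are the first $n$ capacities of such a domain. In particular, ECH capacities are not subadditive, and no one of them is bounded in terms of its predecessors. The domains are built from Legendrian knots with long Reeb chords, and knot Floer homology determines which capacity is the first to detect each knot.
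\end{abstract}

\maketitle

\section{Introduction}

Our aim here is to study which relations hold among the ECH capacities of a star-shaped domain. By such a domain we mean a compact region $X\subset\R^4$ whose boundary is smooth and transverse to the radial vector field. Hutchings~\cite{Quantitative} used embedded contact homology to associate to $X$ a sequence
$$0<c_1(X)\leq c_2(X)\leq\dots<\infty$$
of numbers which are monotone under symplectic embeddings. The asymptotic behaviour of this sequence is rigid: it recovers the volume of $X$~\cite{CGHR}. We shall see that its initial segments are very flexible.

\subsection{Prescribing capacities.}
The problem of finding the relations among a family of symplectic capacities was raised in~\cite{CHLS}. For ECH capacities there is a natural candidate besides monotonicity, namely the subadditivity
\begin{equation}
\label{eq:Subadditive}
c_{k+\ell}\leq c_k+c_\ell.
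\end{equation}
Indeed, in~\cite{Elementary} Hutchings defines ``elementary'' capacities $c_k^{\Alt}$, which satisfy~\eqref{eq:Subadditive} and $c_k^{\Alt}\leq c_k$, and which agree with the $c_k$ on convex and concave toric domains. This leaves open whether the ECH capacities of a general star-shaped domain satisfy~\eqref{eq:Subadditive}, or any weaker inequality bounding later capacities by earlier ones. We prove that they do not.

\begin{theorem}
\label{thm:Realization}
For each $n$ there is a constant $C\geq 1$ with the following property. If $a_1,\dots,a_n$ are positive numbers with $a_k\geq Ca_{k-1}$ for $2\leq k\leq n$, then there is a star-shaped domain $X\subset\R^4$ with
$$c_k(X)=a_k\qquad\text{for $k=1,\dots,n$.}$$
The volume of $X$ can be taken arbitrarily small.
\end{theorem}

Replacing $a_k$ by $C^{k-1}a_k$, we see that every non-decreasing sequence of $n$ positive numbers is realized up to a factor which depends only on $n$. Thus, up to bounded factors, monotonicity is the only relation among $c_1,\dots,c_n$. For two consecutive capacities, no factor is needed:

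\begin{cor}
\label{cor:Pairs}
For each $k\geq 1$ and all $0<a\leq b$, there is a star-shaped domain with $c_k=a$ and $c_{k+1}=b$.
\end{cor}

\begin{cor}
\label{cor:Elementary}
For each $k\geq 2$, the ratio $c_k/c_k^{\Alt}$ is unbounded on star-shaped domains.
\end{cor}

\subsection{Reeb chords.}
The link with knot theory comes from an estimate for Reeb chords. The boundary of a star-shaped domain is the standard contact three-sphere, equipped with a contact form. Let $\Lambda$ be a Legendrian knot in it, of knot type $K$. Legendrian surgery on $\Lambda$ gives a contact structure on $S^3_{\tb(\Lambda)-1}(K)$, whose $\SpinC$ structure we denote by $\spinc_\Lambda$.

\begin{theorem}
\label{thm:Chord}
Let $X$ be star-shaped, and let $\Lambda\subset\partial X$ be a Legendrian knot with $\tb(\Lambda)\geq 2$. Suppose that $N\geq 1$ and that $U^N$ annihilates $\HFred(S^3_{\tb(\Lambda)-1}(K),\spinc_\Lambda)$. Then $\Lambda$ has a Reeb chord of length at most $c_N(X)$.

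In particular, suppose that $K$ is an $L$-space knot, $\rot(\Lambda)=0$, and $\tb(\Lambda)=2s+1\geq 3$. Then one can take $N=V_s(K)$.
\end{theorem}

Here the $V_s(K)$ are the integers extracted from the knot Floer filtration, which we recall in Subsection~\ref{subsec:Surgeries}. Theorem~\ref{thm:Chord} follows quickly from the work of Hutchings and Taubes on the chord conjecture~\cite{ChordOne}. Our main task is to show that the index $N$ cannot be lowered.

\begin{theorem}
\label{thm:Sharp}
For each $N\geq 2$ there is a Legendrian knot type $\Lambda_N$ with the following two properties. In the boundary of any star-shaped domain $X$, every representative of $\Lambda_N$ has a chord of length at most $c_N(X)$. On the other hand, for each $t>0$ there is a star-shaped domain with $c_{N-1}\leq 1$, whose boundary contains a representative of $\Lambda_N$ with no chord of length at most $t$.
\end{theorem}

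The knot $\Lambda_N$ is a Legendrian torus knot. It is chosen so that it becomes a standard unknot after a Legendrian surgery which does not make $c_{N-1}$ infinite. We show that the chords of a standard unknot can be lengthened at no cost to the capacities. Lengthening the chords of $\Lambda_N$ therefore raises $c_N$ and leaves $c_{N-1}$ under control. Theorem~\ref{thm:Realization} comes from doing this for several knots at once.

Here is the plan of the article. Section~\ref{sec:Prelim} collects the results from Floer homology which we use. In Section~\ref{sec:Tall} we introduce contact forms with long chords, and in Section~\ref{sec:Chord} we prove Theorem~\ref{thm:Chord}. Section~\ref{sec:Sums} treats the unknot, by means of connected sums with lens spaces. The knots $\Lambda_N$ are constructed in Section~\ref{sec:Examples}, and Theorem~\ref{thm:Realization} and its corollaries are proved in Section~\ref{sec:Realization}.

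\subsection{Further remarks.}
Kerman and Liang~\cite{KermanLiang} have proved independence results for the Gutt--Hutchings capacities, by quite different methods. The first chord estimate in terms of a capacity is due to Mohnke~\cite{Mohnke}, who uses the displacement energy. The shape of our domains near an unknot is modelled on the thin toric domains of Hermann~\cite{Hermann}. Divisibility of the contact invariant by powers of $U$ was studied by Ozsv\'ath, Stipsicz and Szab\'o~\cite{Planar} and by Karakurt~\cite{Karakurt}. The calculation in Section~\ref{sec:Sums} is a special case of the mechanism behind Wang's connected sum formula~\cite{Wang}; we give a direct proof of the action estimate that we need.

We do not know whether the constant in Theorem~\ref{thm:Realization} can be taken arbitrarily close to $1$.

\section{Floer-theoretic preliminaries}
\label{sec:Prelim}

We work over $\F=\Z/2\Z$, and write $\Tower=\F[U,U^{-1}]/U\F[U]$. Contact structures are cooriented. Every connected contact manifold to which we apply these results is a Stein fillable rational homology three-sphere.

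\subsection{Embedded contact homology}
We follow~\cite{Lectures}. Let $\lambda$ be a nondegenerate contact form on $Y$. An orbit set is a finite collection of embedded closed Reeb orbits with multiplicities, and its action $\Act$ is its total length. The complex $ECC(Y,\lambda)$ is generated by the orbit sets in which hyperbolic orbits have multiplicity one. It splits according to homology classes. The null-homologous summand $ECC(Y,\lambda,0)$ is graded by the ECH index $I$, with $I(\emptyset)=0$, and the parity of $I$ is the number of positive hyperbolic orbits.

For a generic admissible almost-complex structure $J$ on $\R\times Y$, the differential counts holomorphic currents of index one. Each component of $Y$ gives a map $U$, counting currents of index two through a point of that component. These maps strictly decrease action, and in particular $U[\emptyset]=0$. The generators of action less than $L$ span a subcomplex $ECC^L$, with homology $ECH^L$.

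An exact cobordism from $(Y_+,\lambda_+)$ to $(Y_-,\lambda_-)$ has $Y_+$ as its convex end.

\begin{theorem}[{\cite[Theorem~1.9]{ChordTwo}, \cite[Theorem~2.3]{Quantitative}}]
\label{thm:Cobordism}
A connected exact cobordism $W$ between nondegenerate contact manifolds induces maps
$$\Phi^L\colon ECH^L(Y_+,\lambda_+)\longrightarrow ECH^L(Y_-,\lambda_-)$$
with the following properties.
\begin{enumerate}
\item $\Phi^L[\emptyset]=[\emptyset]$, and $\Phi^L\circ U_+=U_-\circ\Phi^L$ for any choice of $U$ maps on the two ends.
\item Fix a cobordism-compatible almost-complex structure which is generic on the ends. Then $\Phi^L$ is induced by a chain map $\phi$, such that the coefficient $\langle\phi\,\Theta_+,\Theta_-\rangle$ is $0$ if there is no broken holomorphic curve from $\Theta_+$ to $\Theta_-$, and is $1$ if the only one is a union of covers of product cylinders.
\item The direct limit of the $\Phi^L$ corresponds, under Taubes's isomorphism, to the map which $W$ induces on monopole Floer homology.
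\end{enumerate}
\end{theorem}

For connected $Y$, define
$$c_k(Y,\lambda)=\inf\{L\ |\ U^k\sigma=[\emptyset]\text{ for some }\sigma\in ECH^L(Y,\lambda,0)\}.$$
By~\cite{Quantitative}, we have $c_k(Y,r\lambda)=r\,c_k(Y,\lambda)$, and $c_k(Y_-,\lambda_-)\leq c_k(Y_+,\lambda_+)$ for an exact cobordism. Hence $c_k(Y,f\lambda)$ is monotone in the positive function $f$, and it extends $C^0$-continuously to degenerate forms. It is finite precisely when $[\emptyset]\in U^k\,ECH(Y,\xi,0)$, a condition on the contact structure $\xi$ alone. The contact forms for the standard structure on $S^3$ correspond to the star-shaped domains, and $c_k(X)=c_k(\partial X)$.

By~\cite{Taubes} and~\cite{KLT}, or by~\cite{CGH}, there are isomorphisms of ungraded $\F[U]$-modules
\begin{equation}
\label{eq:Isomorphism}
ECH(Y,\xi,0)\cong HF^+(-Y,\spinc_\xi)\cong\Tower\oplus\HFred(Y,\spinc_\xi).
\end{equation}
We will not need to know where these send $[\emptyset]$.

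\subsection{Surgeries on knots}
\label{subsec:Surgeries}
A knot $K\subset S^3$ gives a $\Z\oplus\Z$-filtered complex $C=CFK^\infty(K)$. Its quotients $A_s=C\{\max(i,j-s)\geq0\}$ calculate $HF^+$ of large surgeries on $K$~\cite{Knots,Rasmussen}. The projection from $A_s$ to $B=C\{i\geq 0\}$ acts on the towers as $U^{V_s}$, and this defines $V_s=V_s(K)$. These integers are non-increasing in $s$, and $V_{-s}=V_s+s$. For an $L$-space knot, $H_*(A_s)\cong\Tower$ for all $s$~\cite{Lens}. The torus knot $T_{2,2g+1}$ is an $L$-space knot, with
\begin{equation}
\label{eq:TorusKnot}
V_s(T_{2,2g+1})=\max\left(0,\left\lceil\frac{g-s}{2}\right\rceil\right)\qquad\text{for $s\geq 0$.}
\end{equation}

\begin{lemma}
\label{lemma:Surgery}
Let $\Lambda$ be a Legendrian representative of an $L$-space knot $K$, with $\rot(\Lambda)=0$ and $\tb(\Lambda)=2s+1\geq 3$. Then
$$\HFred(S^3_{2s}(K),\spinc_\Lambda)\cong \F[U]/U^{V_s}\oplus\bigoplus_{j\geq 1}\left(\F[U]/U^{V_{(2j+1)s}}\right)^2.$$
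\end{lemma}

\begin{proof}
Since $\rot(\Lambda)=0$, the structure $\spinc_\Lambda$ extends over the trace of the surgery with vanishing first Chern class. It is therefore the one labelled $s$ in the surgery formula of~\cite{Integer}. The mapping cone consists of towers $A_t$ and $B_t$, for $t$ an odd multiple of $s$, with maps $U^{V_t}\colon A_t\to B_t$ and $U^{V_{-t}}\colon A_t\to B_{t+2s}$. For $t\geq 3s$, the smaller of the two exponents arriving at $B_t$ is $V_t$. For $t\leq -s$ it is $V_{2s-t}$, and at $B_s$ both exponents are $V_s$. Diagonalizing gives the stated answer (compare~\cite{Gainullin}).
\end{proof}

\section{Tall contact forms: definitions and basic properties}
\label{sec:Tall}

\begin{defn}
Let $\Lambda=\Lambda_1\cup\dots\cup\Lambda_n$ be a Legendrian link in $(Y,\xi)$, and let $t=(t_1,\dots,t_n)$ be positive numbers. A contact form $\lambda$ for $\xi$ is {\em $t$-tall along $\Lambda$} if its Reeb flow defines an embedding
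$$\coprod_i\Lambda_i\times[0,t_i]\longrightarrow Y.$$
The images of these annuli are called the {\em fins}. We let
$$h_k(Y,\Lambda;t)=\inf\{c_k(Y,\lambda)\ |\ \text{$\lambda$ is $t$-tall along $\Lambda$}\}.$$
\end{defn}

For a knot, a form is $t$-tall exactly when there is no chord of length at most $t$. Tallness is an open condition on $\lambda$ and on $t$, so the infimum can be taken over nondegenerate forms. Clearly $h_k$ is non-decreasing in each $t_i$, and homogeneous of degree one in $t$. For the empty link it is either $0$ or $\infty$.

\begin{lemma}
\label{lemma:Standard}
There are $t$-tall forms whose fins lie in any given neighborhood of $\Lambda$. If $\lambda$ and $\lambda'$ are $t$-tall along Legendrian isotopic links, then there is a contactomorphism $\psi$ of $Y$ such that $\psi^*\lambda'=\lambda$ near the fins of $\lambda$.
\end{lemma}

\begin{proof}
We describe the case of a knot; the components of a link are treated simultaneously. Give $S^1\times\R^2$ the form $dz-p\,dq$, and let
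$$\mathcal O=S^1\times(-\rho,\rho)\times(-\rho,t+\rho).$$
The scalings $s_c(q,p,z)=(q,cp,cz)$, for $0<c\leq 1$, are contact embeddings of $\mathcal O$ in itself. For small $c$ they carry $\mathcal O$ into a standard neighborhood of $\Lambda$. Pushing $dz-p\,dq$ forward, and extending it from a neighborhood of $\{p=0,\ 0\leq z\leq t\}$ over $Y$, proves the first claim.

For the second, apply the Legendrian neighborhood theorem and then the Reeb flow. For small $\rho$ this gives embeddings $e,e'\colon\mathcal O\to Y$, which pull $\lambda$ and $\lambda'$ back to $dz-p\,dq$. After a contact isotopy, $e$ and $e'$ agree on the zero section. Let $g=e^{-1}e'$, which is defined near the zero section. As $c\to 0$, the maps $s_c^{-1}gs_c$ converge smoothly to a fiberwise linear contactomorphism
$$(q,p,z)\mapsto(q,\ f(q)p+f'(q)z,\ f(q)z),\qquad f>0.$$
Such maps form a convex set containing the identity. Hence $es_c$ and $e's_c$ are isotopic through contact embeddings when $c$ is small, and so the same is true of $e$ and $e'$. The contact isotopy extension theorem (see~\cite{Geiges}) now gives $\psi$.
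\end{proof}

\begin{lemma}
\label{lemma:Monotone}
Suppose that $Y'$ is obtained from $Y$ by Legendrian surgery along a link $\Gamma$ disjoint from $\Lambda$. Then
$$h_k(Y,\Lambda;t)\leq h_k(Y',\Lambda;t).$$
\end{lemma}

\begin{proof}
Let $\Gamma'\subset Y'$ be the union of the belt circles. The completed Weinstein cobordism contains the symplectizations of $Y$ and $Y'$, and the Liouville flow identifies $Y-\Gamma$ with $Y'-\Gamma'$. Let $\lambda'$ be $t$-tall on $Y'$. By Lemma~\ref{lemma:Standard}, we can assume that its fins miss $\Gamma'$.

The form $\lambda'$ determines a hypersurface in the completion. The region below it is invariant under the backward flow, and contains a neighborhood of the negative end. So there is a form $\lambda$ on $Y$ whose hypersurface lies strictly below that of $\lambda'$, and which equals $e^{-\delta}\lambda'$ near the fins. For small $\delta>0$ it is $t$-tall. The region between the two hypersurfaces is an exact cobordism, so $c_k(Y,\lambda)\leq c_k(Y',\lambda')$.
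\end{proof}

\section{The chord inequality}
\label{sec:Chord}

We use the following result, which is the main step in the proof of the chord conjecture.

\begin{theorem}[{Hutchings--Taubes~\cite[Section~5]{ChordOne}}]
\label{thm:NoChords}
Let $\lambda$ be nondegenerate, and suppose that $L$ is not the action of an orbit set. If the Legendrian knot $\Lambda\subset Y$ has no chord of length at most $L$, then Legendrian surgery along $\Lambda$ can be realized by an exact cobordism from $(Y',\lambda')$ to $(Y,\lambda)$ for which $\Phi^L$ is an isomorphism.
\end{theorem}

\noindent{\bf Proof of Theorem~\ref{thm:Chord}.}
Suppose there is no such chord. After a small perturbation, the form $\lambda$ on $\partial X$ is nondegenerate, and there is some $L>c_N(S^3,\lambda)$ to which Theorem~\ref{thm:NoChords} applies. Choose $\sigma\in ECH^L(S^3,\lambda)$ with $U^N\sigma=[\emptyset]$. By Theorem~\ref{thm:Cobordism}(1), its preimage $\sigma'$ satisfies $U^N\sigma'=[\emptyset]$. Passing to the null-homologous summand and to the direct limit, we get
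$$[\emptyset]\in U^N\,ECH(Y',\xi',0).$$

By~\eqref{eq:Isomorphism} and the hypothesis on $N$, this submodule is the tower. In monopole Floer homology, the tower is the image of $\overline{HM}$. The surgery coefficient $\tb(\Lambda)-1$ is positive, so the cobordism has $b_2^+=1$, and hence induces the zero map on $\overline{HM}$~\cite{KM}. By Theorem~\ref{thm:Cobordism}(3), $[\emptyset]$ is then sent to zero in $ECH(S^3)$. But it is sent to $[\emptyset]\neq 0$, a contradiction.

The last assertion of the theorem follows from Lemma~\ref{lemma:Surgery}.
\qed

\section{Connected sums with lens spaces}
\label{sec:Sums}

By a standard unknot we mean a Legendrian unknot with $\tb=-1$ in a Darboux ball. This section is devoted to the following result.

\begin{theorem}
\label{thm:Unknot}
Let $\Lambda\subset Y$ be a Legendrian link, possibly empty, and let $O$ be a standard unknot in a Darboux ball disjoint from $\Lambda$. Then for all $t$ and $t'$,
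$$h_k(Y,\Lambda\cup O;(t,t'))=h_k(Y,\Lambda;t).$$
\end{theorem}

We will perform Legendrian surgery on many parallel copies of $O$. This adds a lens space summand, in which $O$ has long chords while the first few capacities are very small.

\subsection{The lens spaces}
Fix $a,b>2t'$ with $a/b$ irrational. For $m\geq 2$, let $M$ be the quotient of
$$\left\{(z_1,z_2)\in\C^2\ \Big|\ \frac{\pi|z_1|^2}{a}+\frac{\pi|z_2|^2}{b}=1\right\}$$
by the action $(z_1,z_2)\mapsto(\zeta z_1,\zeta^{-1}z_2)$ of the $m^{th}$ roots of unity. The standard Liouville form descends to a nondegenerate contact form $\mu$ on $M$. It has exactly two embedded closed orbits $\gamma_1$ and $\gamma_2$. They are elliptic, with actions $a/m$ and $b/m$. Let $O_M\subset M$ be the Legendrian knot given by $|z_1|=|z_2|$ and $\arg(z_1z_2)=0$.

\begin{lemma}
\label{lemma:Lens}
The manifold $M$ has the following properties.
\begin{enumerate}
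\item The pair $(M,O_M)$ is obtained from $(S^3,O)$ by Legendrian surgery along $m-1$ Reeb push-offs of $O$.
\item The form $\mu$ is $t'$-tall along $O_M$.
\item $ECC(M,\mu,0)$ has zero differential. Its generators are $x_0=\emptyset,x_1,x_2,\dots$, where $I(x_j)=2j$ and $Ux_j=x_{j-1}$. Their actions increase with $j$, and $\Act(x_j)\leq j(a+b)/m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\arg(z_1z_2)$ defines a supporting open book with annular pages and binding $\gamma_1\cup\gamma_2$. Its monodromy consists of $m$ right-handed Dehn twists, and $O_M$ is the Legendrian core of a page. For $m=1$ the same description gives $(S^3,O)$. Legendrian surgery on the core of a page adds one right-handed twist (see~\cite{Etnyre}), and this proves~(1).

The Reeb flow increases $\arg(z_1z_2)$ at the rate $2\pi(1/a+1/b)$. So the shortest chord of $O_M$ has length $ab/(a+b)>t'$, proving~(2).

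All generators have even index, so the differential vanishes. By~\eqref{eq:Isomorphism}, the complex is then isomorphic to $\Tower$, and $\emptyset$ is its lowest element because $U\emptyset=0$. Since $U$ decreases action, the $x_j$ are listed in order of increasing action. The $j+1$ generators $(\gamma_1\gamma_2)^i$ with $0\leq i\leq j$ are null-homologous, which gives the estimate.
\end{proof}

\subsection{Curves of small energy}
A {\em flow box} about $p$ is a set $\{x^2+y^2\leq\rho^2,\ |z|\leq\rho\}$, in coordinates centered at $p$ in which $\lambda=dz+\frac12(x\,dy-y\,dx)$. The next lemma is a variant of a compactness argument from~\cite{ChordOne}.

\begin{lemma}
\label{lemma:Confine}
Fix $(Y,\lambda)$, an admissible $J$, a number $A>0$, and a point $p$ which lies on no closed orbit. There are arbitrarily small flow boxes $B'\subset\mathrm{int}(B)$ about $p$, and a number $\epsilon>0$, with the following properties.
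\begin{enumerate}
\item A trajectory which leaves $B$ does not return to it within time $A$.
\item Let $u$ be a $J$-holomorphic current, closed as a subset of $\R\times(Y-B')$, such that
\begin{equation}
\label{eq:AreaBound}
\int_{u\cap([s,s+1]\times Y)}ds\wedge\lambda\leq A\qquad\text{for all $s$.}
\end{equation}
If $\int_ud\lambda<\epsilon$, then $u$ is disjoint from $\R\times\partial B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property~(1) holds for all small $B$, since otherwise a limit of returning trajectories would be a closed orbit through $p$. Take any smaller box $B'$.

If no $\epsilon$ works, there are currents $u_i$ satisfying~\eqref{eq:AreaBound} and meeting $\{0\}\times\partial B$, with $\int_{u_i}d\lambda\to0$. Their areas are locally bounded. By Gromov compactness for currents (see~\cite{Lectures}), a subsequence converges on compact subsets of $\R\times(Y-B')$. The limit $u$ satisfies~\eqref{eq:AreaBound}, and passes through a point $(0,x)$ with $x\in\partial B$. Since $d\lambda$ vanishes on $u$, it contains $\R\times\gamma$, where $\gamma$ is the maximal trajectory through $x$ in $Y-B'$. In at least one direction, $\gamma$ leaves $B$ without meeting $B'$. By~(1) its length exceeds $A$, contradicting~\eqref{eq:AreaBound}.
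\end{proof}

\subsection{Proof of Theorem~\ref{thm:Unknot}}
One inequality is obvious. For the other, let $\lambda$ be a nondegenerate form which is $t$-tall along $\Lambda$. Let $L>c_k(Y,\lambda)$ be a number which is not the action of an orbit set. We will find an $m$, and a form $\lambda'$ on $Y\#M$ which is $(t,t')$-tall along $\Lambda\cup O_M$, such that
\begin{equation}
\label{eq:Goal}
c_k(Y\#M,\lambda')\leq L.
\end{equation}
The theorem then follows from Lemmas~\ref{lemma:Lens}(1) and~\ref{lemma:Monotone}.

\vskip.2cm
\noindent{\bf Choices.}
Fix a generic $J$ on $\R\times Y$, and a point $p$ which lies on no fin and on no closed orbit. Apply Lemma~\ref{lemma:Confine} with $A=2L+2$, to get boxes $B'\subset B$ missing the fins, and a number $\epsilon<1$. Consider the finite set consisting of $L$ and the actions of all orbit sets of action at most $L+1$. Decrease $\epsilon$ until distinct elements of this set differ by more than $\epsilon$. We refer to this as the {\em gap condition}.

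Let $\Gen$ be the finite set of generators of $ECC^L(Y,\lambda,0)$, and put
$$D=2k+2-\min_{\alpha\in\Gen}I(\alpha).$$
By Lemma~\ref{lemma:Lens}(3), we can choose $m$ so large that $\Act(x_D)<\epsilon/4$. Now make the corresponding choices in $M$: a generic almost-complex structure, boxes $B_M'\subset B_M$ missing the fin, and a constant $\epsilon_M<1$ satisfying the gap condition there.

Attach a Weinstein one-handle to $Y\amalg M$, with its feet in $B'$ and $B'_M$. We recall the standard properties of this construction~\cite{Weinstein,FishSiefring}. The resulting form $\lambda'$ on $Y\#M$ agrees with $\lambda$ and $\mu$ outside the neck which replaces $B'\cup B_M'$. The neck contains exactly one embedded closed orbit $\eta$. It is hyperbolic, it bounds a disk in the neck, and $I(\eta)=1$. By taking the handle thin we arrange that $\Act(\eta)<\epsilon/4$. For every $\delta>0$, the handle gives an exact cobordism
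$$W\colon\quad (Y\#M,\lambda')\quad\text{to}\quad(Y,e^{-\delta}\lambda)\amalg(M,e^{-\delta}\mu),$$
which is a piece of the symplectization away from $B'\cup B_M'$.

A small increase of $\lambda'$ inside the neck makes it nondegenerate, and preserves these properties. Note that $\lambda'$ is $(t,t')$-tall along $\Lambda\cup O_M$. Fix $\delta<1/4$ with
\begin{equation}
\label{eq:Delta}
e^\delta(L+\epsilon/2)<L+\epsilon\qquad\text{and}\qquad(e^\delta-1)L<\epsilon_M.
\end{equation}

Choose a generic almost-complex structure on $\R\times(Y\#M)$ which agrees with the given ones outside the neck. This is possible because the curves which miss the neck are already regular. On the completion of $W$, choose a cobordism-compatible structure which, away from $B'\cup B_M'$, is the given one up to a reparametrization of $\R$. Actions on the negative end will always be measured with the unscaled forms $\lambda$ and $\mu$.

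By Lemma~\ref{lemma:Confine}(1), the embedded orbits of $\lambda'$ with action less than $L$ are $\eta$ and orbits of $\lambda$ or $\mu$. Write
$$y_{2j}=x_j,\qquad y_{2j+1}=\eta\,x_j,$$
so that $\Act(y_i)<\epsilon/2$ for $i\leq 2D+1$. Orbit sets on the two sides of the neck bound disjoint surfaces, so $I(\alpha y_i)=I(\alpha)+i$. Let $P$ be the subcomplex of $ECC^L(Y\#M,\lambda',0)$ in degrees at most $2k+2$. By the choice of $D$ and the gap condition, its generators are exactly the $\alpha y_i$ with $\alpha\in\Gen$ and $I(\alpha)+i\leq 2k+2$.

\vskip.2cm
\noindent{\bf Step 1: curves which preserve the action in $Y$.}
Consider a holomorphic curve in $\R\times(Y\#M)$, or a broken curve in $W$, which starts at $\alpha y_i$ with $\alpha\in\Gen$ and $i\leq 2D+1$. Let $\beta$ be the part of its negative end which lies in $Y-B$. We claim:
\begin{itemize}
\item $\Act(\beta)\leq\Act(\alpha)$;
\item if equality holds, then $\beta=\alpha$, and each level consists of the trivial cylinders over $\alpha$ together with a curve lying on the neck side of $\R\times\partial B$.
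\end{itemize}

Indeed, write $\Theta_\pm$ for the two ends. By Stokes' theorem, the part of each level over $Y-B'$ has $d\lambda$-area at most
\begin{equation}
\label{eq:Energy}
e^\delta\Act(\Theta_+)-\Act(\Theta_-),
\end{equation}
and this quantity is non-negative. When it is less than $1$, Stokes' theorem also gives~\eqref{eq:AreaBound} with $A=2L+2$. By~\eqref{eq:Delta}, the quantity~\eqref{eq:Energy} is less than $\Act(\alpha)-\Act(\beta)+\epsilon$. The gap condition gives the first claim.

If $\Act(\beta)=\Act(\alpha)$, then~\eqref{eq:Energy} is less than $\epsilon$, so by Lemma~\ref{lemma:Confine} each level misses $\R\times\partial B$. Its part outside $B$ is then a holomorphic current in $\R\times Y$ of $d\lambda$-area less than $\epsilon$. By the gap condition this area is zero, so the current consists of trivial cylinders. This proves the second claim.

By exactness, a curve with no positive ends is empty. So the only broken curve in $W$ from $\alpha$ to $\alpha$ consists of product cylinders. The same argument applies in $M$, using $B_M$ and the second inequality in~\eqref{eq:Delta}. It shows that for $j\leq D$, the only broken curve from $x_j$ to $x_j$ consists of product cylinders.

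\vskip.2cm
\noindent{\bf Step 2: the local complex.}
We claim that
\begin{equation}
\label{eq:Local}
\partial y_{2j}=y_{2j-1}\qquad\text{for $1\leq j\leq D$.}
\end{equation}
For reasons of action and degree, the only alternative is that $y_{2j}=x_j$ is a cycle. Suppose that it is, and consider $\Phi^{\epsilon/2}[x_j]$. At this action level the negative end has no orbits in $Y$. So its differential vanishes, as does the map $U_Y$ belonging to the component $Y$. Theorem~\ref{thm:Cobordism}(1) gives
$$U_M\Phi^{\epsilon/2}[x_j]=\Phi^{\epsilon/2}U[x_j]=U_Y\Phi^{\epsilon/2}[x_j]=0.$$
But by Step~1 and Theorem~\ref{thm:Cobordism}(2), the coefficient of $x_j$ in $\Phi^{\epsilon/2}[x_j]$ is $1$. The coefficient of $x_{j-1}$ on the left-hand side is therefore $1$, a contradiction. This proves~\eqref{eq:Local}, and it follows that $\partial y_{2j-1}=0$.

\vskip.2cm
\noindent{\bf Step 3: comparison with $Y$.}
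Let $\phi$ be a chain map inducing $\Phi^L$, as in Theorem~\ref{thm:Cobordism}(2). Take its degree-preserving component between the null-homologous summands. Compose this with the projection which sends $\alpha x_0$ to $\alpha$, and $\alpha x_j$ to zero for $j>0$. The projection commutes with $\partial$ and with $U_Y$, since the differential of $M$ vanishes. Also, by~\eqref{eq:Delta} and the gap condition, rescaling $\lambda$ by $e^{-\delta}$ does not change $ECC^L(Y,\lambda,0)$. We thus obtain a chain map
$$\Psi\colon P\longrightarrow Q,$$
where $Q$ is the part of $ECC^L(Y,\lambda,0)$ in degrees at most $2k+2$. On homology in degrees at most $2k$, the map $\Psi$ commutes with $U$ and fixes $[\emptyset]$.

Filter $P$ and $Q$ by $\Act(\alpha)$. These are finite filtrations, and by Step~1 they are preserved by $\partial$ and by $\Psi$. Step~1 also identifies the associated graded objects. Adding the trivial cylinders over $\alpha$ gives a bijection from the currents between $y_i$ and $y_{i-1}$ to those between $\alpha y_i$ and $\alpha y_{i-1}$. So the graded differential of $P$ is $\alpha y_i\mapsto\alpha\,\partial y_i$. By~\eqref{eq:Local}, its homology in degrees at most $2k+1$ has the $\alpha y_0$ as a basis. The graded differential of $Q$ is zero. Finally, by Step~1 and Theorem~\ref{thm:Cobordism}(2), the graded map induced by $\Psi$ sends $\alpha y_0$ to $\alpha$.

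Hence the graded map is an isomorphism on homology in degrees at most $2k+1$. It follows that
$$\Psi_*\colon ECH^L_d(Y\#M,\lambda',0)\longrightarrow ECH^L_d(Y,\lambda,0)$$
is an isomorphism for $d\leq 2k$. Since $L>c_k(Y,\lambda)$, there is a class $\sigma$ of degree $2k$ on the right with $U^k\sigma=[\emptyset]$. Its preimage satisfies the same equation, and~\eqref{eq:Goal} follows.
\qed

\section{Examples}
\label{sec:Examples}

We now construct the knots $\Lambda_N$. Recall that $T_{2,2g+1}$ has a Legendrian representative with $\tb=2g-1$ and $\rot=0$. By stabilizing equally often with both signs, one obtains a representative with $\rot=0$ and any smaller odd value of $\tb$. The following construction can be viewed as a Legendrian handle slide, in the sense of~\cite{DingGeiges}.

\begin{lemma}
\label{lemma:Knots}
For each $N\geq 2$ there is a Legendrian link $\Lambda_N\cup\Gamma_N$ in $S^3$ with the following properties.
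\begin{enumerate}
\item For every contact form $\lambda$, the knot $\Lambda_N$ has a chord of length at most $c_N(S^3,\lambda)$.
\item Legendrian surgery on $\Gamma_N$ gives a rational homology sphere $(Y_N,\xi_N)$ with $\HFred(Y_N,\spinc_{\xi_N})\cong\F[U]/U^N$.
\item In $Y_N$, the knot $\Lambda_N$ is a standard unknot, contained in a small Darboux ball about a point of the belt circle.
\end{enumerate}
There is also a Legendrian knot $\Lambda_1$ which satisfies~(1) with $N=1$.
\end{lemma}

\begin{proof}
Let $K=T_{2,6N-1}$, which has genus $3N-1$. By~\eqref{eq:TorusKnot},
$$V_{N-1}(K)=V_N(K)=N,\qquad V_{3N}(K)=0.$$
Let $\Gamma_N$ represent $K$, with $\tb=2N+1$ and $\rot=0$. Then $Y_N=S^3_{2N}(K)$, and~(2) follows from Lemma~\ref{lemma:Surgery}.

Let $\Lambda_N\subset Y_N$ be a small standard unknot whose spanning disk meets the belt circle once, so that~(3) holds. View it as a Legendrian knot in $S^3-\Gamma_N$. There it is a push-off of $\Gamma_N$ along the surgery framing, so it has knot type $K$. Its punctured spanning disk gives it the framing $2N$, and its contact framing is one less. Thus $\tb(\Lambda_N)=2N-1$ in $S^3$.

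Next, the spanning disk in $Y_N$ and a Seifert surface in $S^3$ form a closed surface in the surgery cobordism. The first Chern class evaluates on this surface as the difference of the two rotation numbers of $\Lambda_N$. The Chern class vanishes because $\rot(\Gamma_N)=0$, and a standard unknot has rotation number zero. So $\rot(\Lambda_N)=0$ in $S^3$. Property~(1) is now Theorem~\ref{thm:Chord} with $s=N-1$.

Finally, let $\Lambda_1$ represent $T_{2,5}$, with $\tb=3$ and $\rot=0$. Theorem~\ref{thm:Chord} applies to it with $V_1(T_{2,5})=1$.
\end{proof}

\begin{lemma}
\label{lemma:Finite}
Let $Z$ be $S^3$, or a contact connected sum of manifolds $Y_N$ with $N>k$. Then $c_k$ is finite for every contact form on $Z$.
\end{lemma}

\begin{proof}
By the K\"unneth formula~\cite{Properties} and~\eqref{eq:Isomorphism}, the module $ECH(Z,\xi,0)$ is a direct sum of $\Tower$ and of modules $\F[U]/U^N$ with $N>k$. In such a module, every element of the kernel of $U$ lies in the image of $U^k$. This applies to $[\emptyset]$.
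\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:Sharp}.}
The first property is Lemma~\ref{lemma:Knots}(1). For the second, Lemma~\ref{lemma:Monotone}, Theorem~\ref{thm:Unknot} and Lemma~\ref{lemma:Finite} give, in turn,
$$h_{N-1}(S^3,\Lambda_N;t)\leq h_{N-1}(Y_N,\Lambda_N;t)=h_{N-1}(Y_N,\emptyset)=0.$$
\qed

\section{Realizing sequences of capacities}
\label{sec:Realization}

\noindent{\bf Proof of Theorem~\ref{thm:Realization}.}
Place $\Lambda_1$ and the links $\Lambda_N\cup\Gamma_N$, for $2\leq N\leq n$, in disjoint Darboux balls in $S^3$. Let $\Lambda=\Lambda_1\cup\dots\cup\Lambda_n$. Legendrian surgery on $\Gamma_{k+1},\dots,\Gamma_n$ produces
$$Z_k=Y_{k+1}\#\cdots\#Y_n,$$
where $Z_n=S^3$. By Lemma~\ref{lemma:Finite}, the numbers
$$b_k=h_k(Z_k,\Lambda_1\cup\dots\cup\Lambda_{k-1};(1,\dots,1))$$
are finite, and $b_1=0$. Set $C=1+\max_kb_k$. This depends only on $n$.

Let $a=(a_1,\dots,a_n)$ be as in the statement, and put $a_0=0$. We use the same letter $a$ for its restriction to a sublink. In $Z_k$, the components $\Lambda_{k+1},\dots,\Lambda_n$ are standard unknots in disjoint Darboux balls which miss the other components. So Lemma~\ref{lemma:Monotone} and repeated use of Theorem~\ref{thm:Unknot} give
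\begin{align*}
h_k(S^3,\Lambda-\Lambda_k;a)&\leq h_k(Z_k,\Lambda-\Lambda_k;a)\\
&=h_k(Z_k,\Lambda_1\cup\dots\cup\Lambda_{k-1};a)\leq b_ka_{k-1}<a_k.
\end{align*}
Hence there is a form $\lambda_k$ on $S^3$, which is $a$-tall along $\Lambda-\Lambda_k$, with $c_k(S^3,\lambda_k)<a_k$.

Fix a form $\lambda$ which is $a$-tall along all of $\Lambda$. By decreasing it outside a thin neighborhood of its fins, we can make its volume as small as we wish. By Lemma~\ref{lemma:Standard}, we can assume that $\lambda_k=\lambda$ near the fins of $\Lambda-\Lambda_k$. Choose a smooth function $f_k\colon S^3\to(0,1]$ which equals $1$ near those fins and satisfies $f_k\lambda\leq\lambda_k$. For $r=(r_1,\dots,r_n)\in[0,1]^n$, define
$$\lambda^r=f_1^{r_1}\cdots f_n^{r_n}\,\lambda.$$

If $r_k=1$, then $\lambda^r\leq\lambda_k$, so $c_k(S^3,\lambda^r)<a_k$. If $r_k=0$, then $\lambda^r=\lambda$ near the fin of $\Lambda_k$. In that case $\Lambda_k$ has no chord of length at most $a_k$, so $c_k(S^3,\lambda^r)>a_k$ by Lemma~\ref{lemma:Knots}(1).

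Thus the continuous function $r\mapsto c_k(S^3,\lambda^r)-a_k$ has opposite signs on the two faces $r_k=0$ and $r_k=1$ of the cube. By the Poincar\'e--Miranda theorem, these $n$ functions have a common zero. The star-shaped domain corresponding to that $\lambda^r$ has the required capacities. Its volume is small because $\lambda^r\leq\lambda$.
\qed

\vskip.2cm
\noindent{\bf Theorem~\ref{thm:Realization} $\Rightarrow$ Corollary~\ref{cor:Pairs}.}
The ratio $c_{k+1}/c_k$ is a continuous function on the connected space of star-shaped domains. It equals $1$ on the ellipsoid $E(1,k)$, for which $c_k=c_{k+1}=k$, and it is unbounded by the theorem. So it takes the value $b/a$, and we finish by rescaling.
\qed

\vskip.2cm
\noindent{\bf Theorem~\ref{thm:Realization} $\Rightarrow$ Corollary~\ref{cor:Elementary}.}
By the properties of the elementary capacities quoted in the introduction, $c_k^{\Alt}\leq k\,c_1^{\Alt}\leq k\,c_1$. For $k\geq 2$ this gives $c_k/c_k^{\Alt}\geq c_2/(k\,c_1)$, which is unbounded.
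\qed

\begin{thebibliography}{99}

\bibitem{CHLS}
K.~Cieliebak, H.~Hofer, J.~Latschev, and F.~Schlenk, \emph{Quantitative symplectic geometry}, in: Dynamics, ergodic theory, and geometry, MSRI Publ. \textbf{54} (2007).

\bibitem{CGH}
V.~Colin, P.~Ghiggini, and K.~Honda, \emph{The equivalence of Heegaard Floer homology and embedded contact homology III: from hat to plus}, Publ. Math. IH\'ES \textbf{139} (2024).

\bibitem{CGHR}
D.~Cristofaro-Gardiner, M.~Hutchings, and V.~G.~B. Ramos, \emph{The asymptotics of ECH capacities}, Invent. Math. \textbf{199} (2015).

\bibitem{DingGeiges}
F.~Ding and H.~Geiges, \emph{Handle moves in contact surgery diagrams}, J. Topol. \textbf{2} (2009).

\bibitem{Etnyre}
J.~Etnyre, \emph{Lectures on open book decompositions and contact structures}, in: Floer homology, gauge theory, and low-dimensional topology, Clay Math. Proc. \textbf{5} (2006).

\bibitem{FishSiefring}
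J.~Fish and R.~Siefring, \emph{Connected sums and finite energy foliations I: contact connected sums}, J. Symplectic Geom. \textbf{16} (2018).

\bibitem{Gainullin}
F.~Gainullin, \emph{The mapping cone formula in Heegaard Floer homology and Dehn surgery in $S^3$}, Algebr. Geom. Topol. \textbf{17} (2017).

\bibitem{Geiges}
H.~Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.

\bibitem{Hermann}
D.~Hermann, \emph{Non-equivalence of symplectic capacities for open sets with restricted contact type boundary}, Pr\'epublication d'Orsay, 1998.

\bibitem{Quantitative}
M.~Hutchings, \emph{Quantitative embedded contact homology}, J. Differential Geom. \textbf{88} (2011).

\bibitem{Lectures}
M.~Hutchings, \emph{Lecture notes on embedded contact homology}, in: Contact and symplectic topology, Bolyai Soc. Math. Stud. \textbf{26} (2014).

\bibitem{Elementary}
M.~Hutchings, \emph{An elementary alternative to ECH capacities}, Proc. Natl. Acad. Sci. USA \textbf{119} (2022).

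\bibitem{ChordOne}
M.~Hutchings and C.~H. Taubes, \emph{Proof of the Arnold chord conjecture in three dimensions I}, Math. Res. Lett. \textbf{18} (2011).

\bibitem{ChordTwo}
M.~Hutchings and C.~H. Taubes, \emph{Proof of the Arnold chord conjecture in three dimensions II}, Geom. Topol. \textbf{17} (2013).

\bibitem{Karakurt}
\c{C}.~Karakurt, \emph{Contact structures on plumbed 3-manifolds}, Kyoto J. Math. \textbf{54} (2014).

\bibitem{KermanLiang}
E.~Kerman and Y.~Liang, \emph{On symplectic capacities and their blind spots}, arXiv preprint, 2021.

\bibitem{KM}
P.~Kronheimer and T.~Mrowka, \emph{Monopoles and three-manifolds}, Cambridge University Press, 2007.

\bibitem{KLT}
\c{C}.~Kutluhan, Y.-J. Lee, and C.~H. Taubes, \emph{$HF=HM$, I--V}, Geom. Topol. \textbf{24} (2020).

\bibitem{Mohnke}
K.~Mohnke, \emph{Holomorphic disks and the chord conjecture}, Ann. of Math. \textbf{154} (2001).

\bibitem{Planar}
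P.~Ozsv\'ath, A.~Stipsicz, and Z.~Szab\'o, \emph{Planar open books and Floer homology}, Int. Math. Res. Not. (2005).

\bibitem{Knots}
P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. \textbf{186} (2004).

\bibitem{Properties}
P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and three-manifold invariants: properties and applications}, Ann. of Math. \textbf{159} (2004).

\bibitem{Lens}
P.~Ozsv\'ath and Z.~Szab\'o, \emph{On knot Floer homology and lens space surgeries}, Topology \textbf{44} (2005).

\bibitem{Integer}
P.~Ozsv\'ath and Z.~Szab\'o, \emph{Knot Floer homology and integer surgeries}, Algebr. Geom. Topol. \textbf{8} (2008).

\bibitem{Rasmussen}
J.~Rasmussen, \emph{Floer homology and knot complements}, Ph.D. thesis, Harvard University, 2003.

\bibitem{Taubes}
C.~H. Taubes, \emph{Embedded contact homology and Seiberg--Witten Floer cohomology I--V}, Geom. Topol. \textbf{14} (2010).

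\bibitem{Wang}
L.~Wang, \emph{A connected sum formula for embedded contact homology}, arXiv preprint, 2023.

\bibitem{Weinstein}
A.~Weinstein, \emph{Contact surgery and symplectic handlebodies}, Hokkaido Math. J. \textbf{20} (1991).

\end{thebibliography}

\end{document}
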